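\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\LS}{\operatorname{L\Sigma}}
\newcommand{\coz}{\operatorname{coz}}
\newcommand{\nw}{\operatorname{nw}}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\Ss}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\bar x}
\newcommand{\bz}{\bar z}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{On the $t$-invariance of some classes of Lindel\"of spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
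Spaces $X$ and $Y$ are $t$-equivalent if $C_p(X)$ and $C_p(Y)$ are homeomorphic. We prove that $t$-equivalent spaces have the same Lindel\"of number, answering a question of Arhangel'skii. An embedding is enough: if $C_p(Y,[0,1])$ is homeomorphic to a subspace of $C_p(X)$, then $l(Y\times Z)\le l(X\times Z)$ for every space $Z$. Under the same assumption $Y$ inherits from $X$ each of the properties of Menger, Hurewicz and Rothberger; the case of the Menger property is another question of Arhangel'skii. It is also shown that $Y$ inherits membership in $\LS(\le\kappa)$ for every infinite $\kappa$, which for $\kappa=\omega$ answers a question of Kubi\'s, Okunev and Szeptycki. The last statement fails for every finite $\kappa\ge2$. All results are proved in ZFC.
\end{abstract}

\maketitle

\section{Preliminaries}

Throughout, a space means a nonempty Tychonoff space; for undefined notions see \cite{Eng} and \cite{Arh2}. The Lindel\"of number $l(X)$ and the network weight $\nw(X)$ are understood to be infinite. We write $I=[0,1]$, and $\coz u=\{y: u(y)\ne0\}$ for a real-valued function $u$.

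The spaces $C_p(X)$, $C_p^*(X)$ and $C_p(X,I)$ consist, respectively, of all continuous real-valued functions on $X$, of the bounded ones, and of those with values in $I$. Each carries the topology of pointwise convergence. Spaces $X$ and $Y$ are \emph{$t$-equivalent} if $C_p(X)$ and $C_p(Y)$ are homeomorphic, and \emph{$l$-equivalent} if they are linearly homeomorphic.

A multivalued mapping $p\colon X\to Y$ may have empty values. It is \emph{usc} if $\{x: p(x)\subseteq V\}$ is open whenever $V\subseteq Y$ is open, and we put $p(A)=\bigcup_{x\in A}p(x)$. Compositions and products of compact-valued usc mappings are again compact-valued usc. Following \cite{KOS}, we write $X\in\LS(\le\kappa)$ if there are a second-countable space $M$ and a compact-valued usc mapping $q\colon M\to X$ such that $q(M)=X$ and all values of $q$ have weight at most $\kappa$. For finite $\kappa$ this means that the values have at most $\kappa$ points.

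All our preservation theorems have the following hypothesis.

\begin{definition}
A continuous mapping $\phi\colon C_p(Y,I)\to C_p(X)$ with $\phi(0)=0$ is \emph{admissible} if
\begin{enumerate}
\item[(A)] for every $y\in Y$ there are a finite set $F\subseteq X$ and a rational $\delta>0$ such that $g(y)<1/2$ whenever $g\in C_p(Y,I)$ and $|\phi(g)(x)|\le\delta$ for all $x\in F$.
\end{enumerate}
We write $Y\preceq X$ if such a mapping exists.
\end{definition}

\begin{proposition}\label{embed}
If $C_p(Y,I)$ is homeomorphic to a subspace of $C_p(X)$, then $Y\preceq X$. In particular, if $X$ and $Y$ are $t$-equivalent, or if $C_p^*(X)$ and $C_p^*(Y)$ are homeomorphic, then $Y\preceq X$ and $X\preceq Y$.
\end{proposition}

\begin{proof}
Given an embedding $\psi$, put $\phi(g)=\psi(g)-\psi(0)$. The set $\{g: g(y)<1/2\}$ is a neighborhood of $0$ and $\phi$ is an embedding, so this set contains the preimage of a basic neighborhood of $0$ in $C_p(X)$. This is (A).
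\end{proof}

The continuity of $\phi$ will mostly be used in the following form.
\begin{enumerate}
\item[(B)] For all $g\in C_p(Y,I)$, $x\in X$ and $\varepsilon>0$ there is a finite set $H\subseteq Y$ such that $|\phi(g')(x)-\phi(g)(x)|<\varepsilon$ whenever $g'\in C_p(Y,I)$ agrees with $g$ on $H$.
\end{enumerate}

\section{The Lindel\"of number is $t$-invariant}

Kubi\'s, Okunev and Szeptycki ask in \cite[Question 7.8]{KOS} whether $t$-equivalence preserves the class $\LS(\le\omega)$. The same question for the class of all Lindel\"of spaces is an old problem of Arhangel'skii (see \cite{Arh1,Arh2}), and we begin with it.

The standard tools for $t$-equivalence involve all finite powers of a space. By the Arhangel'skii--Pytkeev theorem, the tightness of $C_p(X)$ equals $\sup_n l(X^n)$. By a theorem of Okunev \cite{Oku}, a space $t$-equivalent to $X$ is covered by countably many finite-valued usc images of finite powers of $X$. Neither helps when $X$ is Lindel\"of and $X^2$ is not. Velichko \cite{Vel} proved that $l$-equivalence preserves the Lindel\"of property, and Bouziad \cite{Bou} extended this to the Lindel\"of number. Arbit \cite{Arb} showed that uniform homeomorphisms of function spaces preserve Lindel\"of numbers greater than the continuum. To our knowledge, the case of arbitrary homeomorphisms has remained open.

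The plan of enlarging a small subfamily of a cover in $\omega$ steps, and then appealing to the finiteness of supports, goes back to Velichko and Bouziad. What replaces linearity here is a truncation. By (B), multiplying $g$ by a suitable function $u$ with small support hardly changes $\phi(g)$ at a given point. The same $u$ then works on a neighborhood of that point, so the covering properties of $X$ limit the number of truncations that are needed.

\begin{theorem}\label{lindelof}
If $Y\preceq X$, then $l(Y\times Z)\le l(X\times Z)$ for every space $Z$.
\end{theorem}

\begin{proof}
Let $\phi$ be admissible, let $\kappa=l(X\times Z)$, and let $\UU$ be an open cover of $Y\times Z$. Call a pair $(u,W)$ \emph{small} if $u\in C_p(Y,I)$, the set $W\subseteq Z$ is open, and finitely many elements of $\UU$ cover $\coz u\times W$. The pair $(0,Z)$ is small. If $(u,W)$ and $(u',W')$ are small, then so is their \emph{sum}
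\[
\bigl(\min(1,u+u'),\,W\cap W'\bigr).
\]
Consequently, for every finite $H\subseteq Y$ and every $z\in Z$ there is a small pair $(u,W)$ with $u=1$ on $H$ and $z\in W$.

For $w\in C_p(Y,I)$ and a rational $\delta>0$ put
\[
O(w,\delta)=\{x\in X: |\phi(1-w)(x)|>\delta\}.
\]
Let $(x,z)\in O(w,\delta)\times Z$. By (B), there is a finite $H\subseteq Y$ such that $|\phi(g)(x)|>\delta$ for every $g$ that agrees with $1-w$ on $H$. If $(u,W)$ is a small pair with $u=1$ on $H$ and $z\in W$, then
\[
\{x'\in X: |\phi((1-w)u)(x')|>\delta\}\times W
\]
is an open neighborhood of $(x,z)$. The set $O(w,\delta)\times Z$ is $F_\sigma$ in $X\times Z$, so at most $\kappa$ of these neighborhoods cover it. We obtain a family $\Ss(w,\delta)$ of at most $\kappa$ small pairs with the following property:
\begin{enumerate}
\item[$(*)$] for every $(x,z)\in O(w,\delta)\times Z$ there is $(u,W)\in\Ss(w,\delta)$ such that $z\in W$ and $|\phi((1-w)u)(x)|>\delta$.
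\end{enumerate}

In $\omega$ steps we can build a family $\Ss$ of at most $\kappa$ small pairs which contains $(0,Z)$, is closed under sums, and includes $\Ss(w,\delta)$ whenever $(w,W)\in\Ss$ and $\delta>0$ is rational. It suffices to show that the sets $\coz u\times W$, where $(u,W)\in\Ss$, cover $Y\times Z$.

Suppose that $(y,z)$ is not covered. Then $y$ does not belong to
\[
V=\bigcup\{\coz u: (u,W)\in\Ss,\ z\in W\}.
\]
Take $F$ and $\delta$ given by (A) for $y$. By (B) applied to the zero function, there is a finite $G\subseteq Y$ such that
\begin{equation}\label{control}
|\phi(g)(x)|\le\delta\quad\text{whenever $x\in F$ and $g=0$ on $G$.}
\end{equation}
Since $\Ss$ is closed under sums (with repeated summands allowed), there is $(w,W)\in\Ss$ such that $z\in W$ and $w=1$ on $G\cap V$. We have $w(y)=0$, so by (A) some $x\in F$ belongs to $O(w,\delta)$. By $(*)$ there is $(u,W')\in\Ss$ with $z\in W'$ and
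\[
|\phi((1-w)u)(x)|>\delta.
\]
But $1-w$ vanishes on $G\cap V$, and $u$ vanishes outside $V$. So $(1-w)u$ vanishes on $G$, contrary to \eqref{control}.
\end{proof}

\begin{corollary}\label{powers}
If $Y\preceq X$, then $l(Y^n)\le l(X^n)$ for every $n\ge1$. If, moreover, the product of $X$ with every Lindel\"of space is Lindel\"of, then the same is true of $Y$.
\end{corollary}

\begin{proof}
For the first statement, use Theorem~\ref{lindelof} to replace the factors one at a time. The second statement is immediate.
\end{proof}

Together with Proposition~\ref{embed}, this gives

\begin{corollary}
If $X$ and $Y$ are $t$-equivalent, or if $C_p^*(X)$ and $C_p^*(Y)$ are homeomorphic, then $l(X)=l(Y)$. A space $Y$ is Lindel\"of if and only if $C_p(Y)$ embeds in $C_p(X)$ for some Lindel\"of space $X$. \hfill$\Box$
\end{corollary}

\section{The properties of Hurewicz, Menger and Rothberger}

A space is \emph{Menger} if for every sequence $(\UU_n)_{n\in\omega}$ of its open covers there are finite families $\VV_n\subseteq\UU_n$ whose union is a cover. It is \emph{Rothberger} if the families $\VV_n$ can always be chosen with at most one element. It is \emph{Hurewicz} if they can always be chosen so that every point belongs to $\bigcup\VV_n$ for all but finitely many $n$. Each of these properties implies the Lindel\"of property.

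Arhangel'skii asked whether the Menger property is $t$-invariant (see \cite{Arh2,Kru2}). Zdomskyy \cite{Zdo} proved that $l$-equivalence preserves the Hurewicz property and, assuming $\mathfrak u<\mathfrak g$, the Menger property. Krupski \cite{Kru2} removed the set-theoretic assumption. We show that linearity is not needed for any of the three properties.

\begin{theorem}\label{hurewicz}
If $Y\preceq X$ and $X$ is Hurewicz, then $Y$ is Hurewicz.
\end{theorem}

\begin{proof}
Let $\phi$ be admissible, and let $(\UU_n)_{n\in\omega}$ be open covers of $Y$. By Corollary~\ref{powers}, $Y$ is Lindel\"of. So for each $n$ there are functions $v_{n,i}\in C_p(Y,I)$, $i\in\omega$, whose cozero sets form a cover refining $\UU_n$. Put $\chi(t)=\min(1,\max(0,t-1))$ and
\[
w_{n,j}=\chi\Bigl(2^j\max_{i\le j}v_{n,i}\Bigr).
\]
Each set $\coz w_{n,j}$ is covered by finitely many elements of $\UU_n$. For fixed $n$ and $y$, the sequence $(w_{n,j}(y))_j$ is nondecreasing and eventually equal to $1$. Moreover,
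\begin{equation}\label{jump}
w_{n,j}(y)>0\quad\text{implies}\quad w_{n,j+1}(y)=1.
\end{equation}

For $i>j$ put $t_{n,j,i}=(1-w_{n,j})w_{n,i}$. As $i\to\infty$, these functions converge pointwise to $1-w_{n,j}$. Therefore, for each pair $(n,j)$, the open sets
\[
E_{n,j,i}=\{x\in X: |\phi(t_{n,j,i})(x)-\phi(1-w_{n,j})(x)|<2^{-n}\},\qquad i>j,
\]
cover $X$. Apply the Hurewicz property of $X$ to these countably many covers. We get integers $a(n,j)>j$ such that, for each $x\in X$, all but finitely many pairs $(n,j)$ satisfy
\begin{equation}\label{served}
x\in E_{n,j,i}\quad\text{for some $i$ with } j<i\le a(n,j).
\end{equation}
Define $j(n,0)=0$ and $j(n,s+1)=a(n,j(n,s))$. It is enough to prove that every $y\in Y$ belongs to $\coz w_{n,j(n,n)}$ for all large $n$.

Fix $y$, and take $F$ and $\delta$ from (A). By (B), choose a finite $G\subseteq Y$ such that $|\phi(g)(x)|\le\delta/2$ whenever $x\in F$ and $g=0$ on $G$. Let $n$ be so large that $n>2|G|$, $2^{-n}<\delta/2$, and \eqref{served} holds for all $x\in F$ and all $j$. Consider the sets
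\[
R_s=\{y'\in Y: w_{n,j(n,s)}(y')<1,\ w_{n,j(n,s+1)}(y')>0\},\qquad s<n.
\]
By \eqref{jump}, $R_s\cap R_{s'}=\emptyset$ when $s'\ge s+2$. So no point lies in more than two of these sets, and some $R_s$ misses $G$.

Put $j=j(n,s)$. For $j<i\le a(n,j)$ the function $t_{n,j,i}$ vanishes outside $R_s$, and hence on $G$. Now \eqref{served} gives $|\phi(1-w_{n,j})(x)|\le\delta$ for every $x\in F$. By (A), $w_{n,j}(y)>1/2$. Since $j\le j(n,n)$, we get $y\in\coz w_{n,j(n,n)}$.
\end{proof}

In this proof all points of $F$ were handled at the same step $n$. The Menger property does not provide such a common step. The next lemma allows us to handle the points of $F$ one after another, by passing from $0$ to other base functions.

\begin{lemma}\label{base}
Let $\phi\colon C_p(Y,I)\to C_p(X)$ be admissible. Let $(w_k)_{k\in\omega}$ be a nondecreasing sequence in $C_p(Y,I)$ which is eventually equal to $1$ at each point of $V=\bigcup_k\coz w_k$. For $b\in C_p(Y,I)$ write
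\[
b^{(k)}=\max(b,1-w_k).
\]
Assume that $B\subseteq C_p(Y,I)$ contains $0$, and that every $b\in B$ satisfies the following conditions:
\begin{enumerate}
\item[$(a)$] $b$ vanishes outside $V$;
\item[$(b)$] $b^{(j)}w_k\in B$ for all sufficiently large $j$ and all $k\ge j$;
\item[$(c)$] for every $x\in X$, the number $\phi(b)(x)$ is a cluster point of the sequence $(\phi(b^{(k)})(x))_{k\in\omega}$.
\end{enumerate}
Then $V=Y$.
\end{lemma}

\begin{proof}
Suppose that $y\in Y\setminus V$. Take $F=\{x_1,\dots,x_m\}$ and $\delta$ from (A), and put
\[
O_i=\{g\in C_p(Y,I): |\phi(g)(x_i)|<\delta\},\qquad O=O_1\cap\dots\cap O_m.
\]
These are open neighborhoods of $0$. We prove by induction on $r\le m$ that there is $b\in B\cap O$ such that
\[
b^{(k)}\in O_1\cap\dots\cap O_r\quad\text{for all large $k$.}
\]
For $r=m$ this contradicts (A), because $b^{(k)}(y)=1$.

For $r=0$ take $b=0$. Assume that $b$ works for some $r<m$. Fix a finite $H\subseteq Y$ such that every function agreeing with $b$ on $H$ belongs to $O$. Since $b\in O_{r+1}$, condition $(c)$ gives $b^{(j)}\in O_{r+1}$ for infinitely many $j$. Choose such a $j$ so large that $(b)$ applies to it, that $w_j=1$ on $H\cap V$, and that $g=b^{(j)}$ belongs to $O_1\cap\dots\cap O_{r+1}$.

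Fix a finite $H'\subseteq Y$ such that every function agreeing with $g$ on $H'$ belongs to $O_1\cap\dots\cap O_{r+1}$. Choose $k\ge j$ with $w_k=1$ on $H'\cap V$, and put $c=gw_k$. Then $c\in B$ by $(b)$.

On $H\cap V$ we have $w_j=w_k=1$, so $c=b$ there. Outside $V$ both $c$ and $b$ vanish. Thus $c$ agrees with $b$ on $H$, and $c\in O$.

Finally, let $i\ge k$. On $H'\cap V$ we have $c^{(i)}=c=g$, and outside $V$ we have $c^{(i)}=1=g$. Thus $c^{(i)}$ agrees with $g$ on $H'$, and so $c^{(i)}\in O_1\cap\dots\cap O_{r+1}$. This shows that $c$ works for $r+1$.
\end{proof}

We need two classical games. In round $k\in\omega$ of the \emph{Menger game} on a space, ONE plays an open cover and TWO selects a finite subfamily of it. In the \emph{Rothberger game} TWO selects a single element. In both games TWO wins if the selected sets cover the space. The following theorem is due to Hurewicz \cite{Hur} for the first game and to Pawlikowski \cite{Paw} for the second; see also \cite{ST}.

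\begin{proposition}\label{games}
If a space is Menger (respectively, Rothberger), then ONE has no winning strategy in the Menger (respectively, Rothberger) game on it.
\end{proposition}

\begin{theorem}\label{menger}
Let $Y\preceq X$. If $X$ is Menger, then $Y$ is Menger. If $X$ is Rothberger, then $Y$ is Rothberger.
\end{theorem}

\begin{proof}
We treat the two cases together. Let $\phi$ be admissible, and let $(\UU_n)_{n\in\omega}$ be open covers of $Y$. Both properties are preserved by countable unions, so $X\times\omega$ has the same property as $X$. We describe a strategy for ONE in the corresponding game on $X\times\omega$.

At the beginning of round $k$, ONE has an integer $n_k$, functions $u_i\in C_p(Y,I)$ for $i<k$, and a finite set $B_k\subseteq C_p(Y,I)$. Initially $n_0=0$ and $B_0=\{0\}$. Put
\[
w_k=\min\Bigl(1,\ k\sum_{i<k}u_i\Bigr),\qquad b^{(k)}=\max(b,1-w_k).
\]
For each $x\in X$, use (B) to choose a nonempty finite set $H_{k,x}\subseteq Y$ such that
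\[
|\phi(g)(x)-\phi(b^{(k)})(x)|<2^{-k}
\]
whenever $b\in B_k$ and $g$ agrees with $b^{(k)}$ on $H_{k,x}$. Enumerate this set, and for $i<|H_{k,x}|$ choose $U_{k,x,i}\in\UU_{n_k+i}$ containing its $i$th point. Take $v_{k,x}\in C_p(Y,I)$ which equals $1$ on $H_{k,x}$ and vanishes outside $\bigcup_iU_{k,x,i}$. For $b\in B_k$ the function
\[
t_{k,x,b}=\max\bigl(b,(1-w_k)v_{k,x}\bigr)
\]
agrees with $b^{(k)}$ on $H_{k,x}$. Therefore
\[
E_{k,x}=\bigl\{x'\in X: |\phi(t_{k,x,b})(x')-\phi(b^{(k)})(x')|<2^{-k}\text{ for all }b\in B_k\bigr\}
\]
is an open neighborhood of $x$. ONE plays the cover $\{E_{k,x}\times\{j\}: x\in X,\ j\in\omega\}$.

For each set selected by TWO, fix one point $x$ that represents it in this form, and let $X_k$ be the set of these points. Thus $X_k$ is finite, and it is a singleton in the Rothberger game. With the convention $\max\emptyset=0$, put
\begin{gather*}
u_k=\max_{x\in X_k}v_{k,x},\qquad n_{k+1}=n_k+\max_{x\in X_k}|H_{k,x}|,\\
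B_{k+1}=B_k\cup\{b^{(j)}w_k: j\le k,\ b\in B_j\}.
\end{gather*}
This completes the description of the strategy.

By Proposition~\ref{games}, TWO wins some play in which ONE follows this strategy. We apply Lemma~\ref{base} to the resulting sequence $(w_k)$ and to $B=\bigcup_kB_k$. Here $V=\bigcup_k\coz u_k$. The assumptions on $(w_k)$ and conditions $(a)$ and $(b)$ hold by construction.

To check $(c)$, fix $b\in B$ and $x'\in X$. The set $\{x'\}\times\omega$ is covered in the play, but only finitely many of its points are covered in each round. So there are infinitely many $k$ such that $b\in B_k$ and $x'\in E_{k,x(k)}$ for some $x(k)\in X_k$. Along these $k$, the functions $t_{k,x(k),b}$ converge pointwise to $b$. Indeed, at a point of $V$ the factor $1-w_k$ is eventually $0$, while outside $V$ all the functions $v_{k,x(k)}$ vanish. Hence $\phi(t_{k,x(k),b})(x')\to\phi(b)(x')$. By the definition of $E_{k,x(k)}$, also $\phi(b^{(k)})(x')\to\phi(b)(x')$ along these $k$.

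It follows that $V=Y$. So the sets $U_{k,x,i}$, where $k\in\omega$, $x\in X_k$ and $i<|H_{k,x}|$, cover $Y$. The cover $\UU_n$ is used only in a round $k$ with $n_k\le n<n_{k+1}$, and there is at most one such round. In that round at most $|X_k|$ of its elements are taken. This is a finite number, and it is at most one in the Rothberger game.
\end{proof}

\begin{corollary}
The properties of Menger, Hurewicz and Rothberger are $t$-invariant. \hfill$\Box$
\end{corollary}

\section{The classes $\LS(\le\kappa)$}

We return to the question of Kubi\'s, Okunev and Szeptycki. They observe in \cite{KOS} that, by Okunev's theorem, the answer would be positive if $\LS(\le\omega)$ were closed under finite-valued usc images. The difficulty is that a finite-valued usc image of a metrizable compactum need not be metrizable, as the double arrow space shows. We prove that the mappings arising from function spaces cannot split points in this way.

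For homeomorphisms, the existence of mappings with property $(a)$ below is due to Okunev \cite{Oku}; the new assertion is $(b)$. Controlling sets of minimal size, on which its proof is based, were used in the study of $t$-equivalence by Marciszewski \cite{Mar} and Krupski \cite{Kru1}.

\begin{theorem}\label{usc}
If $Y\preceq X$, then there are finite-valued usc mappings $p_{n,k}\colon X^n\to Y$, for $n,k\ge1$, such that
\begin{enumerate}
\item[$(a)$] $Y=\bigcup_{n,k}p_{n,k}(X^n)$;
\item[$(b)$] $\nw(p_{n,k}(A))\le\nw(A)$ for every $A\subseteq X^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\phi$ be admissible. We identify each $g\in C_p(Y,I)$ with its extension to $\beta Y$. For $\bx=(x_1,\dots,x_n)\in X^n$ write $\|g\|_{\bx}=\max_i|\phi(g)(x_i)|$; this is a continuous function of $\bx$. Define
\[
p_{n,k}(\bx)=\{q\in\beta Y: g(q)\le1/2\text{ for every $g$ with }\|g\|_{\bx}<1/k\}.
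\]
By (A), every point of $Y$ belongs to one of these sets. Now fix $n$ and $k$, and write $p=p_{n,k}$. The graph of $p$ is closed in $X^n\times\beta Y$, because the conditions $\|g\|_{\bx}<1/k$ and $g(q)>1/2$ are open. So $p$ is usc as a mapping into $\beta Y$.

Say that a finite set $G\subseteq\beta Y$ \emph{controls} $\bx$ if $\|g\|_{\bx}\le1/(2k)$ for every $g$ that vanishes on a neighborhood of $G$ in $\beta Y$. If $G$ controls $\bx$, then
\begin{equation}\label{inside}
p(\bx)\subseteq G.
\end{equation}
Indeed, for $q\notin G$ there is a function $g$ that vanishes near $G$ and has $g(q)=1$. By (B), every $\bx$ is controlled by a finite subset of $Y$. Hence $p$ is a finite-valued usc mapping into $Y$, and $(a)$ holds.

Let $A\subseteq X^n$ and $\kappa=\nw(A)$. We first find at most $\kappa$ continuous functions on $\beta Y$ which separate the points of each set $p(\bx)$ with $\bx\in A$. Let $A_m$ consist of those $\bx\in A$ for which the least size of a controlling subset of $\beta Y$ is $m$. By \eqref{inside}, we need only consider $m\ge2$. The set
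\[
R=\bigl\{(\bx,q_1,\dots,q_m)\in X^n\times(\beta Y)^m: \{q_1,\dots,q_m\}\text{ controls }\bx\bigr\}
\]
is closed. To see this, note that a point outside $R$ yields a function $g$ with $\|g\|_{\bx}>1/(2k)$ vanishing on an open set that contains all the $q_i$, and the same $g$ serves for all nearby points.

Let $\bx\in A_m$. The section $R(\bx)\subseteq(\beta Y)^m$ is compact. By the minimality of $m$, each tuple in it has pairwise distinct entries. For $\theta\in C_p(Y,I)$, let $T_\theta$ be the open set of all tuples in $(\beta Y)^m$ on whose entries $\theta$ takes $m$ distinct values. By compactness, there is a finite set $\Theta_{\bx}$ of functions such that
\[
R(\bx)\subseteq\bigcup\{T_\theta:\theta\in\Theta_{\bx}\}.
\]
The projection along $(\beta Y)^m$ is a closed mapping. So this union also contains $R(\bz)$ for all $\bz$ in some neighborhood $N_{\bx}$ of $\bx$. If $\bz\in N_{\bx}\cap A_m$, then $R(\bz)\ne\emptyset$, and by \eqref{inside} some $\theta\in\Theta_{\bx}$ is one-to-one on $p(\bz)$.

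Since $l(A_m)\le\kappa$, at most $\kappa$ of the sets $N_{\bx}$ cover $A_m$. Collecting the corresponding sets $\Theta_{\bx}$ for all $m$, we get a family $\Theta$ of size at most $\kappa$ that separates the points of each $p(\bz)$ with $\bz\in A$.

The set $\Gamma=\{(\bz,y):\bz\in A,\ y\in p(\bz)\}$ is closed in $A\times\beta Y$. The mapping
\[
A\times\beta Y\to A\times I^\Theta,\qquad (\bz,q)\mapsto\bigl(\bz,(\theta(q))_{\theta\in\Theta}\bigr),
\]
is perfect, being a product of perfect mappings, and it is one-to-one on $\Gamma$. Its restriction to $\Gamma$ is therefore an embedding, so $\nw(\Gamma)\le\kappa$. Since $p(A)$ is a continuous image of $\Gamma$, we get $(b)$.
\end{proof}

\begin{corollary}\label{lsigma}
Let $\kappa$ be an infinite cardinal. If $Y\preceq X$ and $X\in\LS(\le\kappa)$, then $Y\in\LS(\le\kappa)$. In particular, the class $\LS(\le\omega)$ is $t$-invariant.
\end{corollary}

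\begin{proof}
Let $q\colon M\to X$ witness that $X\in\LS(\le\kappa)$. The mappings $p_{n,k}\circ q^n\colon M^n\to Y$ are compact-valued and usc, and their images cover $Y$. By Theorem~\ref{usc}$(b)$, their values have network weight at most $\kappa$. Being compact, these values have weight at most $\kappa$. Together the mappings define the required usc mapping on the sum of the spaces $M^n$, indexed by the pairs $(n,k)$. This sum is second-countable.
\end{proof}

The class $\LS(\le1)$ consists of the spaces with a countable network, so it is $t$-invariant as well. The other finite classes are not.

\begin{example}
Let $A=\omega_1\cup\{\infty\}$ be the one-point compactification of a discrete space of size $\omega_1$, and let $n\ge2$. By \cite[Theorem 4.5]{KOS}, $A\in\LS(\le2)$ and $A^n\notin\LS(\le n)$. On the other hand, it is well known that $A$ and $A^n$ are $l$-equivalent. Indeed, by inclusion and exclusion every $f\in C_p(A^n)$ can be written uniquely as
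\[
f(x)=\sum_{s\subseteq n}f_s(x|s),
\]
where $f_s\in c_0(\omega_1^s)$ is extended by zero to $A^s$, and $f_\emptyset$ is a constant. Each value of $f_s$ is a finite linear combination of values of $f$, and conversely. Hence both $C_p(A^n)$ and $C_p(A)$ are linearly homeomorphic to $\R\times c_0(\omega_1)$ with the pointwise topology. So $\LS(\le n)$ is not even preserved by $l$-equivalence.
\end{example}

\section{Open questions}

Our proofs use a continuous mapping from $C_p(Y,I)$ into $C_p(X)$, and they do not seem to apply to mappings in the other direction.

\begin{question}
Let $X$ be Lindel\"of, and suppose that there is a continuous open mapping of $C_p(X)$ onto $C_p(Y)$. Is $Y$ Lindel\"of?
\end{question}

\begin{question}
Let $Y\preceq X$, and suppose that every closed discrete subspace of $X$ is countable. Does $Y$ have the same property?
\end{question}

\begin{question}
Let $X$ and $Y$ be $t$-equivalent compact spaces, and let $X$ belong to the class $\operatorname{KL\Sigma}(\le\omega)$ of \cite{KOS}. Does $Y$ belong to this class?
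\end{question}

\end{document}
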